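\documentclass[letterpaper,DIV=15]{scrartcl}
\usepackage{amssymb,amsthm,mathtools}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{\LARGE A Stable Bulk Spectral Gap for the Non-Abelian Phase of Kitaev's Honeycomb Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\minisec{Abstract}
We consider Kitaev's honeycomb spin model with the three-spin interaction that produces its non-Abelian phase. For arbitrary positive exchange couplings and all sufficiently weak three-spin couplings, we prove that the ground states on large tori are vortex-free and that each vortex costs an energy bounded below uniformly in the volume. In the non-Abelian phase, this gives exactly three low-lying states, separated by a uniform gap from the rest of the many-body spectrum. The gap and the three states survive every sufficiently weak finite-range perturbation, including those that create and move vortices. The proofs treat the invariant flux sectors separately and take all local estimates from bulk states, so that the gapless chiral edge modes never enter.

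{\small\tableofcontents}

\section{Introduction}

Kitaev's honeycomb Hamiltonian \cite{Kit06},
\begin{equation}\label{eq:H}
H=-\sum_{\langle jj'\rangle_\alpha}J_\alpha\,\sigma_j^\alpha\sigma_{j'}^\alpha
-\kappa\sum_{\langle jl\rangle_\alpha\langle lj'\rangle_{\alpha'}}\sigma_j^\alpha\sigma_l^{\alpha''}\sigma_{j'}^{\alpha'},
\end{equation}
is the standard model of a chiral quantum spin liquid. It acts on spins $1/2$ on the honeycomb lattice, whose bonds are labeled by their direction $\alpha\in\{x,y,z\}$. The second sum runs over unordered pairs of bonds with a common site $l$, and $\alpha''$ is the label of the third bond at $l$. This term models the effect of a weak magnetic field. Kitaev showed that $H$ conserves a $\bZ_2$-flux through each hexagon, and that it reduces to free Majorana fermions once the fluxes are fixed. If the $J_\alpha$ satisfy the strict triangle inequalities and $\kappa\neq0$, the vortex-free fermions have a gap and Chern number $\pm1$. The model is then predicted to be in a stable gapped phase, with non-Abelian Ising anyons, a chiral edge mode, and three ground states on the torus \cite{Kit06,RG00,KSV09}.

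The exact solution does not prove that $H$ is gapped. There are exponentially many flux sectors, and one needs a lower bound on the energy in all of them. For $\kappa=0$ and two equal couplings, Lieb's theorem \cite{Lieb94,MN96} shows that a vortex-free sector has the lowest energy, but it gives no gap between the sectors. Its proof uses reflection positivity. The mirror symmetry is lost when the three couplings are distinct, and the positivity is lost when $\kappa\neq0$. The vortex energies in \cite{Kit06} are computed numerically. The closest rigorous results concern the $\pi$-flux phase on the square lattice. Goller and Porta \cite{GP25} derived an energy cost per flux defect from chessboard estimates, and Bachmann, Goller and Porta \cite{BGP} obtained a gapped phase of toric-code type. Both works concern reflection positive, non-chiral models.

Stability is a second difficulty. The general theorems \cite{BHM10,MZ13,NSY22} start from frustration-free Hamiltonians whose restrictions to finite regions have controlled gaps. The operator \eqref{eq:H} is not of this kind, and its restrictions carry edge modes. The theorems for free fermions \cite{DS19,Has19} do not allow for a dynamical gauge field, whereas a generic spin perturbation creates vortices. Gap and stability results have recently appeared for the Laughlin state \cite{OAI1,OAI2} and for the triangular quantum dimer model \cite{Xu26}. To our knowledge, neither the gap nor its stability has been proved for the non-Abelian phase of \eqref{eq:H}. In this paper we prove both for all sufficiently small $\kappa\neq0$.

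\subsection{Main results}

Let $L$ be even and $\bT=(\bZ/L\bZ)^2$. Each cell $n\in\bT$ contains two sites $n^\circ,n^\bullet$. The site $n^\circ$ is joined to $(n+e_1)^\bullet$, $(n+e_2)^\bullet$ and $n^\bullet$ by an $x$-, $y$- and $z$-bond, respectively. We write $\Lambda$ for the set of sites. The box $B_r(n)$ consists of the sites whose cell is at $\ell^\infty$-distance at most $r$ from $n$.

Throughout, $J_x,J_y,J_z>0$, and $E_1\le E_2\le\dots$ are the eigenvalues of $H$ on $\cH=(\mathbb{C}^2)^{\otimes\Lambda}$, counted with multiplicity. For a hexagon $p$, let $W_p=\prod_{j\in p}\sigma_j^{\alpha(j,p)}$, where $\alpha(j,p)$ labels the bond leaving $p$ at $j$. The $W_p$ commute with each other and with $H$. A hexagon with $W_p=-1$ is a \emph{vortex}, and $N=\frac12\sum_p(1-W_p)$ counts the vortices.

\begin{theorem}[Vortex Gap]\label{thm:vortex}
For every $J=(J_x,J_y,J_z)$ there are $\Delta>0$, $\kappa_0\in(0,1]$ and $L_0$ such that, for all $|\kappa|\le\kappa_0$ and all even $L\ge L_0$,
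\[
H\ \ge\ E_1+\Delta N .
\]
\end{theorem}

No symmetry of the couplings is assumed, and the fermions may be gapless. The proof is completed in Subsection~\ref{sec:proof12}.

Following \cite{Kit06}, we say that $J$ is in \emph{phase A} if one coupling exceeds the sum of the other two, and in \emph{phase B} if each is smaller than the sum of the other two. We express the many-body gap through $\Delta$ and
\begin{equation}\label{eq:fg}
m:=\min_{k\in[0,2\pi]^2}\sqrt{|f(k)|^2+g(k)^2},\qquad
\begin{aligned}
f(k)&:=J_xe^{ik_1}+J_ye^{ik_2}+J_z,\\
g(k)&:=-8\kappa\sin\tfrac{k_1}{2}\,\sin\tfrac{k_2}{2}\,\sin\tfrac{k_1-k_2}{2}.
\end{aligned}
\end{equation}

\begin{theorem}[Bulk Spectral Gap]\label{thm:gap}
Let $|\kappa|\le\kappa_0$. Suppose either that $J$ is in phase B, $\kappa\neq0$ and $d=3$, or that $J$ is in phase A and $d=4$. Then $\gamma:=\min\{m,\Delta\}>0$, and there are $C,c>0$ such that, for all even $L\ge L_0$,
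\[
E_d-E_1\le Ce^{-cL},\qquad E_{d+1}-E_d\ge2\gamma-Ce^{-cL}.
\]
In phase B, if $m\le\Delta$, then $E_{d+1}-E_d\to2m$ as $L\to\infty$.
\end{theorem}

In phase B the number $m$ is of order $|\kappa|$, while $\Delta$ does not depend on $\kappa$. For small $\kappa$, the theorem thus identifies the limiting gap exactly.

For the last result, we write $\cO(r^{-\infty})$ for a quantity bounded by $C_ar^{-a}$ for every $a>0$.

\begin{theorem}[Stability]\label{thm:stab}
Under the assumptions of Theorem~\ref{thm:gap}, for every $R$ there are $s_0>0$ and $L_1$ with the following property. Let $L\ge L_1$ be even, and let $V=\sum_{n\in\bT}V_n$ with $V_n=V_n^*$ supported in $B_R(n)$ and $\|V_n\|\le1$. Then, for $|s|\le s_0$, the eigenvalues $E_i(s)$ of $H+sV$ satisfy
\[
E_d(s)-E_1(s)=\cO(L^{-\infty}),\qquad E_{d+1}(s)-E_d(s)\ge\gamma .
\]
Moreover, let $P(s)$ be the spectral projection of the $d$ lowest eigenvalues. If $A$ is supported in a box of radius $R$, then $P(s)AP(s)$ differs from a multiple of $P(s)$ by $\|A\|\,\cO(L^{-\infty})$ in norm. All constants depend only on $J,\kappa,R$.
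\end{theorem}

This is proved in Subsection~\ref{sec:proof3}. It covers Zeeman fields, Heisenberg and off-diagonal exchange, and weak disorder.

The threshold $s_0$ depends on $\kappa$. In particular, we do not prove that a Zeeman field alone opens a gap in phase B at $\kappa=0$. We also do not treat large $\kappa$ or construct the anyons.

\subsection{Invariant subspaces and the proof strategy}

Our approach is modeled on the one that Warzel and Young \cite{WY21} developed for a truncated Haldane pseudopotential with low-lying edge states; see also \cite{You23}. They isolate an invariant subspace containing the ground states. They bound the energy in its complement by charging each excluded configuration for a local defect. Inside the subspace, they run their local gap estimates on bulk states only, which removes the edge states.

Here the invariant subspace is $\cC=\ker N$, and the defects are the vortices. Once the $d$ lowest states are known to lie in $\cC$, we have
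\[
E_{d+1}=\min\big\{E_{d+1}(H|_{\cC}),\ E_1(H|_{\cC^\perp})\big\}.
\]
The three parts of the argument are as follows.
\begin{enumerate}
\item The restriction to $\cC$ is diagonalized explicitly (Section~\ref{sec:sectors}). The martingale method used in \cite{WY21} is not needed for this part.
\item On $\cC^\perp$ we write the energy as an integral of log-determinants over a frequency $t$ (Section~\ref{sec:vortex}). High frequencies charge each vortex a fixed amount. At intermediate frequencies, a determinant inequality excludes any appreciable energy gain. At low frequencies, the possible gain per vortex is small because there are few low-energy modes.
\item For stability, we replace the ground-state projections of open boxes by operators which test for the \emph{bulk} vacuum in a vortex-free box (Section~\ref{sec:stab}). They yield the relative form bound needed in the scheme of Bravyi, Hastings and Michalakis \cite{BHM10}.
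\end{enumerate}
Log-determinants of this kind were used for flux problems by Lieb and Loss \cite{LL93}. Applying H\"older's inequality to transfer matrices, as we do in the second part, is a classical route to chessboard estimates \cite{FL78}. What makes it work here without mirror symmetry is that the resulting bound depends only on the singular values of the individual zigzag chains.

\section{Flux sectors and their state spaces}\label{sec:sectors}

\subsection{The Majorana representation}

We recall the construction of \cite{Kit06}; the projection onto physical states is discussed further in \cite{PCL11}. Each site carries four Majorana operators $b_j^x,b_j^y,b_j^z,c_j$. The space $\cH$ is the \emph{physical} subspace on which all $D_j=b_j^xb_j^yb_j^zc_j$ equal one, and there $\sigma_j^\alpha=ib_j^\alpha c_j$.

For an $\alpha$-bond, set $u_{jj'}=ib_j^\alpha b_{j'}^\alpha=-u_{j'j}$. These operators commute, and each of their joint eigenspaces is a copy of the irreducible representation $\cF$ of the $c_j$. A choice $u$ of their eigenvalues $\pm1$ is a \emph{gauge field}. In products over bonds, we always orient bonds from $\circ$ to $\bullet$. Then $W_p$ is the product of $u$ over the bonds of $p$. The number $N(u)$ of vortices is even, since every bond belongs to two hexagons.

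Conjugation by $D_j$ is a gauge transformation: it reverses $c_j$ and the three $u_{jj'}$. The space $\cH$ is an orthogonal sum of invariant subspaces, the \emph{flux sectors}, one for each gauge class. Given any representative $u$, the sector is identified with the subspace of $\cF$ on which $\prod_jD_j=1$. This is one of the two eigenspaces of the fermion parity. On it, $H$ acts as $H_u=\frac12\sum_{j,j'}h_u(j,j')c_jc_{j'}$, where the nonzero entries of $h_u$ are
\[
h_u(j,j')=iJ_\alpha u_{jj'}\ \text{ for }\langle jj'\rangle_\alpha,\qquad
h_u(j,j')=-i\kappa\,\epsilon_{\alpha\alpha'\alpha''}u_{jl}u_{lj'}\ \text{ for }\langle jl\rangle_\alpha\langle lj'\rangle_{\alpha'} .
\]
The matrix $h_u$ is Hermitian and purely imaginary. For $|\kappa|\le1$, its norm is at most $\bar J:=J_x+J_y+J_z+6$.

For $\varphi\in\mathbb{C}^\Lambda$, put $c(\varphi)=\sum_j\varphi_jc_j$ and $a(\varphi)=c(\bar\varphi)/\sqrt2$, so that $\|a(\varphi)\|\le\|\varphi\|$. If $\varphi_i$ are orthonormal eigenvectors for the positive eigenvalues $\varepsilon_i$ of $h_u$, then the $a(\varphi_i)$ are fermionic annihilation operators, and
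\begin{equation}\label{eq:diag}
H_u=E(u)+2\sum_i\varepsilon_i\,a(\varphi_i)^*a(\varphi_i),\qquad E(u):=-\tfrac12\Tr|h_u| .
\end{equation}
For invertible $h_u$, the ground state of $H_u$ in $\cF$ is unique, and we call it the \emph{vacuum}. Its parity is the sign of $\Pf(-ih_u)$, up to a sign independent of $J$ and $\kappa$ \cite{Kit01}.

\subsection{The vortex-free sectors}

There are four vortex-free gauge classes $u_\theta$, $\theta\in\{0,\frac12\}^2$, corresponding to periodic or antiperiodic boundary conditions in the two directions. Fourier transformation gives
\begin{equation}\label{eq:bloch}
h_{u_\theta}\cong\bigoplus_{k\in\cK_\theta}\begin{bmatrix}g(k)&if(k)\\-i\overline{f(k)}&-g(k)\end{bmatrix},\qquad\cK_\theta:=\frac{2\pi}{L}(\bT+\theta),
\end{equation}
with $f,g$ as in \eqref{eq:fg}. The eigenvalues are $\pm(|f|^2+g^2)^{1/2}$. The next lemma is the familiar parity count \cite{RG00,KSV09,PCL11}, which we include with its proof.

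\begin{lem}[Physical Vacua]\label{lem:parity}
For $\theta\neq0$, the lowest eigenvalue of $H$ in the sector of $u_\theta$ is $E(u_\theta)$. If $m>0$, the vacuum for $\theta=0$ is physical in phase A and is not physical in phase B.
\end{lem}

\begin{proof}
Consider first the reference point $J=(0,0,1)$, $\kappa=0$. There the vacuum has $\sigma_j^z\sigma_{j'}^z=1$ on every $z$-bond, where $\sigma^z_j$ stands for $ib_j^zc_j$. The $x$- and $y$-bonds form $L$ closed zigzag chains. For each chain,
\[
\prod_jD_j=\pm\prod u\cdot\prod_j\sigma_j^z,
\]
with products over its sites and bonds. By translation invariance, the sign is the same for all chains. In a vortex-free field, $\prod u$ is also the same for all chains. Since $L$ is even, $\prod_{j\in\Lambda}D_j=1$ on all four vacua.

Hence a vacuum is physical exactly when its Pfaffian has the same sign as at the reference point. In a real Fourier basis, \eqref{eq:bloch} gives
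\[
\Pf(-ih_{u_\theta})=\pm\prod_{k=-k}f(k)\prod_{\{k,-k\},\ k\neq-k}\big(|f(k)|^2+g(k)^2\big).
\]
The sign in front does not depend on $J,\kappa$, because the Pfaffian of each block is a polynomial in these parameters. At the reference point, all factors equal one.

For $\theta\neq0$, the first product is empty. Thus either the vacuum is physical, or there is a zero mode and $E(u_\theta)$ is attained in both parities. For $\theta=0$, the first product is
\[
(J_x+J_y+J_z)(J_y+J_z-J_x)(J_x+J_z-J_y)(J_z-J_x-J_y),
\]
which is positive in phase A and negative in phase B.
\end{proof}

\subsection{Restrictions to vortex-free boxes}

Let $u_\star$ be any one of the four vortex-free fields, and write $h_\star=h_{u_\star}$. We call $B_r(n)$ \emph{clean} for $u$ if $r\le L/4$ and no vortex has a vertex in it. The standard basis vector of a site $j$ is denoted by $\delta_j$.

\begin{lem}[Clean Boxes]\label{lem:clean}
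Let $r\ge1$.
\begin{enumerate}
\item If $N(u)\ge1$ or $r\le L/4$, then $B_r(n)$ fails to be clean for at most $16r^2N(u)$ cells $n$.
\item If $B_r(n)$ is clean, there is a gauge in which $u=u_\star$ on all bonds inside $B_r(n)$. In this gauge, $h_u^\ell\delta_j=h_\star^\ell\delta_j$ for $j\in B_{r-\ell}(n)$. In particular, for a polynomial $\phi$ of degree at most $r$, the diagonal entries of $\phi(h_u)$ and $\phi(h_\star)$ agree in the cell $n$, for all $\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
1. A hexagon lies in a $2\times2$ block of cells, so it meets at most $(2r+2)^2\le16r^2$ boxes. If $r>L/4$, the total number of cells is less than $16r^2$.

2. The box is a connected planar graph whose bounded faces are vortex-free hexagons. Hence $u$ and $u_\star$ are gauge equivalent on it. A matrix element $h_u(j',j)$ involves only sites whose cells are within distance one of the cell of $j$. Finally, diagonal entries are gauge invariant.
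\end{proof}

\section{Proof of a uniform vortex gap}\label{sec:vortex}

The goal of this section is the following bound on the sectors which make up $\cC^\perp$.

\begin{proposition}[Energy per Vortex]\label{prop:cost}
There are $\Delta>0$, $\kappa_0\in(0,1]$ and $L_0$, depending only on $J$, such that
\[
E(u)\ge E(u_\star)+\Delta N(u)
\]
whenever $N(u)\ge1$, $u_\star$ is vortex-free, $|\kappa|\le\kappa_0$ and $L\ge L_0$.
\end{proposition}

In this section $N=N(u)\ge1$, $|\kappa|\le1$ and $L\ge4$. The constants $C,c>0$ depend only on $J$. Since $\int_0^\infty\log(1+x^2/t^2)\,dt=\pi|x|$, we have
\begin{equation}\label{eq:freq}
E(u)-E(u_\star)=\frac1{2\pi}\int_0^\infty\Xi_\kappa(t)\,dt,\qquad
\Xi_\kappa(t):=\log\det(t^2+h_\star^2)-\log\det(t^2+h_u^2).
\end{equation}

\subsection{High frequencies and the three-spin term}

\begin{lem}[High Frequencies]\label{lem:high}
There is $t_1\ge1$, depending only on $J$, such that
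\begin{align}
\Xi_0(t)&\ge4(J_xJ_yJ_z)^2\,N\,t^{-6}&&\text{for }t\ge t_1,\label{eq:high}\\
|\Xi_\kappa(t)-\Xi_0(t)|&\le C|\kappa|\,N\,(t^{-2}+t^{-6})&&\text{for }t>0.\label{eq:kappa}
\end{align}
\end{lem}

\begin{proof}
For $\kappa=0$ and $t>\bar J$,
\[
\Xi_0(t)=\sum_{\ell\ge1}\frac{(-1)^{\ell+1}}{\ell\,t^{2\ell}}\Tr\big(h_\star^{2\ell}-h_u^{2\ell}\big).
\]
The traces are sums over closed walks. A closed walk of length at most six either uses each bond an even number of times, in which case its weight does not depend on $u$, or goes once around a hexagon. A hexagon $p$ gives twelve such walks, each of weight $(J_xJ_yJ_z)^2W_p$. Thus the terms $\ell=1,2$ vanish, and the term $\ell=3$ equals $8(J_xJ_yJ_z)^2Nt^{-6}$. By Lemma~\ref{lem:clean}, $|\Tr(h_\star^{2\ell}-h_u^{2\ell})|\le C\ell^2\bar J^{2\ell}N$. For $t\ge2\bar J$, the remaining terms therefore sum to at most $CNt^{-8}$ in absolute value. This proves \eqref{eq:high}.

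For \eqref{eq:kappa}, set $X_u=(\bar J^2-h_u^2)/(t^2+\bar J^2)$, and define $X_\star$ likewise. Then $0\le X_u\le q:=\bar J^2/(t^2+\bar J^2)<1$, and
\[
\Xi_\kappa(t)=\sum_{\ell\ge1}\ell^{-1}\Tr\big(X_u^\ell-X_\star^\ell\big).
\]
By Lemma~\ref{lem:clean}, the diagonal entries of $X_u^\ell$ and $X_\star^\ell$ agree identically in $\kappa$ outside a set of at most $C\ell^2N$ sites. Also $\|\partial_\kappa X_u^\ell\|\le C\ell q^{\ell-1}/(t^2+\bar J^2)$. Hence
\[
|\partial_\kappa\Xi_\kappa(t)|\le\frac{CN}{t^2+\bar J^2}\sum_{\ell\ge1}\ell^2q^{\ell-1}\le CN\,\frac{(t^2+\bar J^2)^2}{t^6}.\qedhere
\]
\end{proof}

\subsection{A determinant inequality without mirror symmetry}

For $t>0$ and $\sigma\ge0$, let $\lambda_+(\sigma)>\lambda_-(\sigma)\ge0$ be determined by
\[
\lambda_++\lambda_-=t^2+\sigma^2+J_z^2,\qquad\lambda_+\lambda_-=\sigma^2J_z^2 .
\]

\begin{lem}[Cyclic Block Matrices]\label{lem:holder}
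Let $F_i,S_i$, $i\in\bZ/L\bZ$, be square matrices of the same size, with $S_i$ unitary. Define $(Tv)_i=F_iv_i+J_zS_iv_{i+1}$. Then
\[
\det(t^2+T^*T)\le\prod_i\prod_\sigma\big(\lambda_+(\sigma)^{L/2}+\lambda_-(\sigma)^{L/2}\big)^{2/L},
\]
where $\sigma$ runs over the singular values of $F_i$, with multiplicity.
\end{lem}

\begin{proof}
By continuity we may assume that all $F_i$ are invertible. The left side is the modulus of the determinant of the map $(v,w)\mapsto(Tv+tw,\ tv-T^*w)$. In the unitarily equivalent variables $\zeta_i=(v_i,S_{i-1}^*w_{i-1})$, the $i$th pair of components of this map is $P_i\zeta_i+Q_i\zeta_{i+1}$, where
\[
P_i=\begin{bmatrix}F_i&0\\t&-J_z\end{bmatrix},\qquad
Q_i=\begin{bmatrix}J_zS_i&tS_i\\0&-F_i^*S_i\end{bmatrix}.
\]
With $\cT_i=-Q_i^{-1}P_i$, block elimination gives
\begin{equation}\label{eq:transfer}
\det(t^2+T^*T)=\Big(\prod_i\prod_\sigma\sigma J_z\Big)\,\big|\det(1-\cT_L\cdots\cT_1)\big| .
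\end{equation}

Insert a singular value decomposition $F_i=U\Sigma\tilde U^*$. Then
\[
P_i=(U\oplus\tilde U)\begin{bmatrix}\Sigma&0\\t&-J_z\end{bmatrix}(\tilde U^*\oplus\tilde U^*),\qquad
Q_i=(U\oplus\tilde U)\begin{bmatrix}J_z&t\\0&-\Sigma\end{bmatrix}(U^*S_i\oplus U^*S_i).
\]
Up to unitary factors on both sides, $\cT_i$ is therefore the direct sum of the matrices
\[
\begin{bmatrix}J_z&t\\0&-\sigma\end{bmatrix}^{-1}\begin{bmatrix}\sigma&0\\t&-J_z\end{bmatrix}
=\frac1{\sigma J_z}\begin{bmatrix}\sigma^2+t^2&-tJ_z\\-tJ_z&J_z^2\end{bmatrix}.
\]
These are positive definite, so the singular values of $\cT_i$ are $\lambda_\pm(\sigma)/(\sigma J_z)$.

Now $\det(1-X)$ is the trace of $\bigwedge(-X)$ on the full exterior algebra, and $\bigwedge$ is multiplicative. H\"older's inequality for Schatten norms gives
\[
\big|\det(1-\cT_L\cdots\cT_1)\big|\le\prod_i\big\|{\textstyle\bigwedge}\cT_i\big\|_L=\prod_i\det\big(1+|\cT_i|^L\big)^{1/L}.
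\]
Substitute the singular values and use \eqref{eq:transfer}.
\end{proof}

\begin{cor}[Intermediate Frequencies]\label{cor:mid}
For $\tau\in(0,1]$ there are $C_\tau,c_\tau>0$, depending only on $\tau$ and $J$, such that $\Xi_0(t)\ge-C_\tau L^2e^{-c_\tau L}$ for all $t\in[\tau,t_1]$.
\end{cor}

\begin{proof}
For $\kappa=0$, the matrix $h_u$ only connects the two sublattices. Hence $\det(t^2+h_u^2)=\det(t^2+T^*T)^2$ with $T(j,j')=J_\alpha u_{jj'}$, where $j$ is of type $\circ$ and $j'$ of type $\bullet$. If we group the sites into the $L$ zigzag chains, $T$ has the form in Lemma~\ref{lem:holder}. Here $F_i$ is the hopping within a chain, and $S_i$ is a signed permutation matrix which comes from the $z$-bonds.

Each chain is a ring. Whatever $u$ is, the singular values of $F_i$ are thus $|J_x+J_ye^{i\xi}|$, where $\xi$ runs over the $L$ solutions of either $e^{iL\xi}=1$ or $e^{iL\xi}=-1$. Set
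\[
\Phi(\xi,\xi')=\log\big(t^2+|J_x+J_ye^{i\xi}+J_ze^{i\xi'}|^2\big),
\]
and let $\bar\Phi$ be its mean over $[0,2\pi]^2$. We have $t^2+|\sigma+J_ze^{i\xi'}|^2=|\sqrt{\lambda_+}+\sqrt{\lambda_-}\,e^{i\xi'}|^2$. Jensen's formula and a shift of $\xi'$ therefore give
\[
\log\lambda_+\big(|J_x+J_ye^{i\xi}|\big)=\frac1{2\pi}\int_0^{2\pi}\Phi(\xi,\xi')\,d\xi' .
\]

Uniformly for $t\in[\tau,t_1]$, the ratio $\lambda_-/\lambda_+$ stays away from one, because $\lambda_+-\lambda_-\ge t^2$. Moreover, $\Phi$ is analytic and bounded in a fixed complex neighborhood of the real torus, so its Riemann sums converge exponentially fast. Lemma~\ref{lem:holder} now yields
\[
\log\det(t^2+h_u^2)\le2L^2\bar\Phi+C_\tau L^2e^{-c_\tau L}.
\]
On the other hand, $\log\det(t^2+h_\star^2)=2\sum_{k\in\cK_\theta}\Phi(k_2-k_1,-k_1)$ by \eqref{eq:bloch}. This equals $2L^2\bar\Phi$ up to an error of the same size.
\end{proof}

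\subsection{Low frequencies}

The bound \eqref{eq:kappa} is not integrable at $t=0$, and we have no control of the low-lying spectrum of $h_u$. The next estimate avoids both problems by discarding the contribution of $h_u$ near the vortices, which has a favorable sign.

\begin{lem}[Low Frequencies]\label{lem:low}
For $\tau\in(0,1]$,
\[
\int_0^\tau\Xi_\kappa(t)\,dt\ge\tau\,\Xi_\kappa(\tau)-CN\sqrt\tau\,\log^2(2/\tau).
\]
\end{lem}

\begin{proof}
Let $t\le1$, $G_u=(t^2+h_u^2)^{-1}$ and $G_\star=(t^2+h_\star^2)^{-1}$. Then $\Xi_\kappa'(t)=2t\Tr(G_\star-G_u)$. We will show that
\begin{equation}\label{eq:res}
\Tr(G_\star-G_u)\le CN\,t^{-5/2}\log^2(2/t).
\end{equation}
One integration then gives $\Xi_\kappa(t)\ge\Xi_\kappa(\tau)-CNt^{-1/2}\log^2(2/t)$ for $t\le\tau$, and a second gives the lemma.

We first bound $\Tr G_\star$. Suppose $|f(k)|\le\varepsilon\le\bar J$. Then $|J_z+J_xe^{ik_1}|$ is within $\varepsilon$ of $J_y$, so $\cos k_1$ lies in an interval of length $C\varepsilon$. Hence $k_1$ lies in one of two arcs of length $C\sqrt\varepsilon$. Given $k_1$, the momentum $k_2$ lies in an arc of length $C\varepsilon$. The number of such $k\in\cK_\theta$ is therefore at most $C(1+L\sqrt\varepsilon)(1+L\varepsilon)$. Summing over dyadic values of $\varepsilon\ge t$ and dropping $g^2$, we find
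\begin{equation}\label{eq:dos}
\Tr G_\star\le2\sum_{k\in\cK_\theta}\frac1{t^2+|f(k)|^2}\le C\big(t^{-2}+Lt^{-3/2}+L^2t^{-1/2}\big).
\end{equation}

Put $r=\lceil C_0t^{-1}\log(2/t)\rceil$, with $C_0$ chosen below. We split the trace in \eqref{eq:res} into two parts.

\emph{Cells for which $B_r(n)$ is not clean.} Here we drop the nonnegative diagonal entries of $G_u$. Each cell contributes $L^{-2}\Tr G_\star$ to the trace of $G_\star$. By Lemma~\ref{lem:clean}, the fraction of such cells is at most $\min\{1,\ 4r\sqrt N/L,\ 16r^2N/L^2\}$. Apply these three bounds to the three terms in \eqref{eq:dos}, respectively. The total is at most
\[
CN\big(t^{-2}+rt^{-3/2}+r^2t^{-1/2}\big)\le CN\,t^{-5/2}\log^2(2/t).
\]

\emph{Cells for which $B_r(n)$ is clean.} Let $\rho\ge r$ be the largest integer for which $B_\rho(n)$ is clean. The function $(t^2+x^2)^{-1}$ is analytic and bounded by $4t^{-2}$ for $|\operatorname{Im}x|\le t/2$. By Bernstein's theorem, it is approximated on $[-\bar J,\bar J]$ by a polynomial of degree $\rho$ with error at most $Ct^{-3}e^{-ct\rho}$. By Lemma~\ref{lem:clean}, this also bounds the difference of the diagonal entries of $G_\star$ and $G_u$ in the cell $n$, and at most $C\rho^2N$ cells have a given value of $\rho$. The total is at most
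\[
CNt^{-3}\sum_{\rho\ge r}\rho^2e^{-ct\rho}\le CNt^{-6}e^{-ctr/2}.
\]
This is bounded by $CN$ if $C_0$ is large enough, which proves \eqref{eq:res}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:vortex} and~\ref{thm:gap}}\label{sec:proof12}

\begin{proof}[Proof of Proposition~\ref{prop:cost}]
Set $c_0=\frac45(J_xJ_yJ_z)^2t_1^{-5}$. Apply Lemma~\ref{lem:low}, then \eqref{eq:kappa}, and finally \eqref{eq:high} and Corollary~\ref{cor:mid}:
\begin{align*}
\int_0^\infty\Xi_\kappa\,dt
&\ge\tau\,\Xi_0(\tau)+\int_\tau^\infty\Xi_0\,dt-CN\big(\sqrt\tau\log^2(2/\tau)+|\kappa|\tau^{-5}\big)\\
&\ge c_0N-CN\sqrt\tau\log^2(2/\tau)-CN|\kappa|\tau^{-5}-t_1C_\tau L^2e^{-c_\tau L}.
\end{align*}
Choose first $\tau$, then $\kappa_0$, and then $L_0$, so that each of the three error terms is at most $c_0N/6$. By \eqref{eq:freq}, the claim holds with $\Delta=c_0/(4\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vortex}]
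Take $u_\star=u_\theta$ with $\theta\neq0$. Then $E(u_\star)\ge E_1$ by Lemma~\ref{lem:parity}. In a sector with vortices, $H\ge E(u)\ge E_1+\Delta N(u)$. In the other sectors there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
In phase A, $f$ has no zeros. In phase B with $\kappa\neq0$, a zero of $g$ requires two of the numbers $e^{ik_1},e^{ik_2},1$ to coincide. If $f$ also vanished there, one coupling would equal the sum of the other two. So $m>0$ in both cases.

Consequently, $(|f|^2+g^2)^{1/2}$ is real analytic. Its Riemann sums $-E(u_\theta)$ differ from each other by at most $Ce^{-cL}$. Set
\[
E_*:=\min_\theta E(u_\theta).
\]
By Lemma~\ref{lem:parity}, exactly $d$ of the four vacua are physical, and their energies lie in $[E_*,E_*+Ce^{-cL}]$. All other vortex-free eigenstates contain a fermion, so they have energy at least $E_*+2m$ by \eqref{eq:diag}. The remaining sectors have $N\ge2$, and hence energy at least $E_*+2\Delta$ by Proposition~\ref{prop:cost}. Thus
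\begin{equation}\label{eq:spec}
E_*\le E_1\le E_d\le E_*+Ce^{-cL},\qquad E_{d+1}\ge E_*+2\gamma .
\end{equation}
In phase B, the one-fermion states of the sector $\theta=0$ are physical. The lowest of them has energy $E_*+2m+o(1)$, which gives the last assertion.
\end{proof}

\section{Proof of the stability of the bulk gap}\label{sec:stab}

We now fix $J,\kappa$ as in Theorem~\ref{thm:gap} and a range $R$. Constants may depend on these, but not on $L$. Let $P$ be the projection onto the $d$ physical vortex-free vacua. Fix $u_\star=u_\theta$ with $\theta\neq0$, and let $\omega$ be the expectation in its vacuum. We use $\omega$ both for spin operators and for operators on $\cF$.

For any gauge field $u$, let $\pi_u$ be the spectral projection of $h_u$ for $[m/2,\infty)$. Let $N_+$ be the number of fermions in the modes of $\ran\pi_u$. By \eqref{eq:diag} and Proposition~\ref{prop:cost},
\begin{equation}\label{eq:count}
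H-E_*\ \ge\ \Delta N+mN_+ .
\end{equation}
The spectrum of $h_\star$ avoids $(-m,m)$. Hence $\pi_\star:=\pi_{u_\star}$ is the projection onto all of its positive modes, and $\pi_\star+\overline{\pi_\star}=1$.

\subsection{Local estimates avoiding edge states}

We first show that a vector which is almost killed by the bulk annihilation operators of a region looks like the vacuum there. It is essential that the error grows only polynomially with the size of the region.

\begin{lem}[Approximate Vacua]\label{lem:vac}
Let $B\subseteq\Lambda$ and $\varepsilon\in(0,1]$. Suppose $\psi\in\cF$ satisfies $\|\psi\|\le1$ and $\|a(\pi_\star\delta_j)\psi\|\le\varepsilon$ for all $j\in B$. Then every even polynomial $A$ in the $c_j$, $j\in B$, satisfies
\[
\big|\langle\psi,(A-\omega(A))\psi\rangle\big|\le C|B|\sqrt\varepsilon\,\|A\| .
\]
\end{lem}

\begin{proof}
Let $\chi$ be the indicator of $B$. Let $\varphi_i$ be orthonormal eigenvectors for the eigenvalues $\mu_i\ge\varepsilon$ of $\pi_\star\chi\pi_\star$. There are at most $|B|$ of them. Since $\varphi_i=\mu_i^{-1}\pi_\star\chi\varphi_i$ and $\|\chi\varphi_i\|^2=\mu_i$, we have $\|a(\varphi_i)\psi\|^2\le|B|\varepsilon$. The projection $\Pi$ onto the common kernel of the $a(\varphi_i)$ satisfies $1-\Pi\le\sum_ia(\varphi_i)^*a(\varphi_i)$. Hence
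\begin{equation}\label{eq:Pi}
\|(1-\Pi)\psi\|\le|B|\sqrt\varepsilon .
\end{equation}

Let $\pi$ be the projection onto the span of the $\varphi_i$, so that $\|(\pi_\star-\pi)\chi\|\le\sqrt\varepsilon$. Then $\pi'=1-\pi-\bar\pi$ is a real orthogonal projection with $\|\pi'\chi\|\le2\sqrt\varepsilon$. Choose a real orthonormal basis $(\eta_l)$ of $\ran\pi'$ whose first members, at most $|B|$ in number, span $\ran(\pi'\chi)$. The other members vanish on $B$.

Since $A$ is even, it commutes with $c((1-\chi)\eta_l)$. Thus $\|[c(\eta_l),A]\|\le4\sqrt\varepsilon\|A\|$, and this commutator vanishes for all but at most $|B|$ indices. Apply to $A$ all of the commuting contractions
\[
X\mapsto\tfrac12\big(X+c(\eta_l)Xc(\eta_l)\big).
\]
The result $A'$ satisfies $\|A-A'\|\le2|B|\sqrt\varepsilon\|A\|$. It is even and commutes with every $c(\eta_l)$, so it is a polynomial in the $a(\varphi_i)$ and their adjoints. Therefore $\Pi A'\Pi=\omega(A')\Pi$. Together with \eqref{eq:Pi}, this proves the claim.
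\end{proof}

For an operator $0\le S\le1$ on $\ran\pi_u$, let $\Gamma(S)$ be its second quantization on $\cF$. It acts as $S^{\otimes\ell}$ on states with $\ell$ fermions in $\ran\pi_u$ and trivially on the other modes. We use three standard properties:
\begin{equation}\label{eq:Gamma}
S\le S'\ \Rightarrow\ \Gamma(S)\le\Gamma(S'),\qquad
1-\Gamma(S)\le d\Gamma(1-S),\qquad
a(\varphi)\Gamma(S)=\Gamma(S)a(S\varphi).
\end{equation}
Here $d\Gamma$ is the additive second quantization and $\varphi\in\ran\pi_u$.

Let $\chi_{n,r}$ be the indicator of $B_r(n)$. For $1\le r\le L/4$, define an operator on $\cH$, sector by sector, by
\[
M_r(n):=\begin{cases}\Gamma(1-\pi_u\chi_{n,r}\pi_u)&\text{if }B_r(n)\text{ is clean for }u,\\0&\text{otherwise.}\end{cases}
\]
The formula is gauge covariant and preserves parity, so $M_r(n)$ is well defined. It involves only modes of the Hamiltonian on the whole torus. No boundary is introduced at the edge of the box.

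\begin{lem}[Bulk Vacuum Tests]\label{lem:M}
Let $1\le r\le L/4$.
\begin{enumerate}
\item $M_r(n)$ is a positive contraction, is nonincreasing in $r$, and satisfies $M_r(n)P=P$. Moreover,
\[
\sum_{n\in\bT}\big(1-M_r(n)\big)\le Cr^2(H-E_*).
\]
\item If the spin operator $A$ is supported in $B_{r/4}(n)$, then
\[
\big\|M_r(n)^{1/2}\,(A-\omega(A))\,M_r(n)^{1/2}\big\|\le\|A\|\,\cO(r^{-\infty}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
1. The first assertions follow from the definition and \eqref{eq:Gamma}. By Lemma~\ref{lem:clean}, the boxes which are not clean contribute at most $16r^2N$ to the sum. Since $\sum_n\chi_{n,r}\le(2r+1)^2$, the clean boxes contribute at most $(2r+1)^2N_+$. Now use \eqref{eq:count}.

2. We may assume $r\ge16$. Write $M=M_r(n)$ and $\chi=\chi_{n,r}$.

\emph{Reduction to a fermionic operator.} Each product of Pauli matrices commutes or anticommutes with each $W_p$. Let $A^\natural$ be the part of the Pauli expansion of $A$ which commutes with all $W_p$. It is an average of conjugates of $A$, so $\|A^\natural\|\le\|A\|$. On the range of $M$, all hexagons meeting the support of $A$ have $W_p=1$. Hence $M^{1/2}AM^{1/2}=M^{1/2}A^\natural M^{1/2}$, and likewise $\omega(A)=\omega(A^\natural)$.

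Write a Pauli product occurring in $A^\natural$ as a Majorana monomial. The bonds on which it reverses $u$ all touch $B_{r/4}(n)$, and each hexagon contains an even number of them. They therefore form closed dual curves, and so they are the edge boundary of a set of sites $X\subseteq B_{r/4+2}(n)$. Multiplying by $\prod_{j\in X}D_j$ does not change the action on $\cH$. The resulting monomial commutes with every $u_{jj'}$. It is thus a product of operators $u_{jj'}$ and an even number of $c_j$, all inside $B_{r/2}(n)$.

In each sector in which $B_r(n)$ is clean, choose the gauge of Lemma~\ref{lem:clean}. In all these sectors, $A^\natural$ then acts as one and the same even polynomial $\hat A$ in the $c_j$, $j\in B_{r/2}(n)$. Conjugation by a $c_j$ outside the box fixes $\hat A$ and exchanges the two parities. Hence $\|\hat A\|\le\|A\|$ on all of $\cF$. Also $\omega(\hat A)=\omega(A)$.

\emph{The annihilation operators.} Fix such a sector and a site $j\in B_{r/2}(n)$. Choose smooth functions $\phi_1\le\mathbf 1_{[m/2,\infty)}\le\phi_2$, both equal to $\mathbf 1_{(0,\infty)}$ outside $(-m,m)$. On $[-\bar J,\bar J]$, they are approximated by polynomials of degree at most $r/2$ with error $\cO(r^{-\infty})$. Since $\phi_i(h_\star)=\pi_\star$, Lemma~\ref{lem:clean} gives
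\[
\|\phi_i(h_u)\delta_j-\pi_\star\delta_j\|=\cO(r^{-\infty}),\qquad\|(1-\chi)\pi_\star\delta_j\|=\cO(r^{-\infty}).
\]
By the spectral theorem, $\|(\pi_u-\phi_1(h_u))\delta_j\|\le\|(\phi_2-\phi_1)(h_u)\delta_j\|$. It follows that $\|\pi_u\delta_j-\pi_\star\delta_j\|=\cO(r^{-\infty})$.

With $S=1-\pi_u\chi\pi_u$, we have $M^{1/2}=\Gamma(S^{1/2})$. The last identity in \eqref{eq:Gamma} yields
\[
\|a(\pi_u\delta_j)M^{1/2}\|\le\|S^{1/2}\pi_u\delta_j\|=\|(1-\chi)\pi_u\delta_j\|=\cO(r^{-\infty}).
\]
Thus $\|a(\pi_\star\delta_j)M^{1/2}\|=\cO(r^{-\infty})$, uniformly in the sector. Apply Lemma~\ref{lem:vac} with $B=B_{r/2}(n)$ to $\hat A$ and to $\psi=M^{1/2}\psi'$, for an arbitrary unit vector $\psi'$. This bounds the numerical radius, and hence the norm, in each sector. The operator $M^{1/2}A^\natural M^{1/2}$ preserves the sectors, so the claim follows.
\end{proof}

\subsection{A relative form bound}

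We call an operator $Z$ \emph{quasi-local at $n$ of size $\eta$} if $\|Z\|\le C\eta$ and, for every $r\ge1$, it is within $\eta\,\cO(r^{-\infty})$ in norm of an operator supported in $B_r(n)$. The constants must be uniform in $L$, $n$ and any further parameters. For such $Z$, Lemma~\ref{lem:M} gives
\begin{equation}\label{eq:ltqo}
\big\|M_r(n)^{1/2}(Z-\omega(Z))M_r(n)^{1/2}\big\|\le\eta\,\cO(r^{-\infty}),\qquad
\|P(Z-\omega(Z))P\|\le\eta\,\cO(L^{-\infty}).
\end{equation}
The second bound is the first one at $r=L/4$, compressed by $P$.

\begin{proposition}[Relative Bound]\label{prop:rel}
For each $n\in\bT$, let $Z_n$ be self-adjoint, commute with $P$, and be quasi-local at $n$ of size $\eta$. Then
\[
\pm\sum_n\big(Z_n-\omega(Z_n)\big)\le C\eta\,(H-E_*)+\eta\,\cO(L^{-\infty}).
\]
\end{proposition}

\begin{proof}
Fix $n$, and put $Y=Z_n-\omega(Z_n)$ and $M_r=M_r(n)$. Since $Y$ commutes with $P$, \eqref{eq:ltqo} implies $\omega(Y^2)\le\|PYP\|^2\le\eta^2\cO(L^{-\infty})$. The operator $Y^2$ is quasi-local of size $\eta^2$. Applying \eqref{eq:ltqo} to it gives
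\begin{equation}\label{eq:YM}
\|YM_r^{1/2}\|\le\eta\,\cO(r^{-\infty}),\qquad1\le r\le L/4 .
\end{equation}

Let $2^K\in(L/8,L/4]$, and define
\[
Q_0=1-M_1,\qquad Q_l=M_{2^{l-1}}-M_{2^l}\quad(1\le l\le K),\qquad Q_{K+1}=M_{2^K}.
\]
These operators are nonnegative and sum to one. For $l\ge1$ we have $Q_l\le M_{2^{l-1}}$. So \eqref{eq:YM} gives $\|YQ_l^{1/2}\|\le\eta\beta_l^2$ for all $l\ge0$, with numbers $\beta_l\le C_a2^{-al}$ for every $a$. Since $Y$ is self-adjoint,
\[
\|Q_l^{1/2}YQ_{l'}^{1/2}\|\le\eta\min\{\beta_l^2,\beta_{l'}^2\}\le\eta\beta_l\beta_{l'} .
\]
For any $\psi\in\cH$, the Cauchy--Schwarz inequality now yields
\[
|\langle\psi,Y\psi\rangle|\le\eta\Big(\sum_l\beta_l\|Q_l^{1/2}\psi\|\Big)^2\le C\eta\sum_l\beta_l\langle\psi,Q_l\psi\rangle .
\]
Use $Q_l\le1-M_{2^l}$ for $l\le K$ and $Q_{K+1}\le1$, and sum over $n$. By Lemma~\ref{lem:M}, the terms $l\le K$ contribute at most $C\eta\sum_l4^l\beta_l\,\langle\psi,(H-E_*)\psi\rangle$, and $\sum_l4^l\beta_l\le C$. The last term contributes at most $C\eta L^2\beta_{K+1}\|\psi\|^2=\eta\,\cO(L^{-\infty})\|\psi\|^2$.
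\end{proof}

\subsection{Proof of Theorem~\ref{thm:stab}}\label{sec:proof3}

We follow the continuity argument of \cite{BHM10,MZ13}. It suffices to consider $s\in[0,1]$, since $V$ can be replaced by $-V$. Set $H(s)=H+sV$ and $\tau_t^s(A)=e^{itH(s)}Ae^{-itH(s)}$.

We use the spectral flow of Hastings and Wen \cite{HW05} in the form established in \cite[Sections 2 and 4]{BMNS12} and \cite[Section 6]{NSY19}. There is a real function $w$ with $\int w=1$, which decays faster than every power and whose Fourier transform vanishes outside $(-\gamma,\gamma)$. There are also unitaries $U(s)$ with $U(0)=1$ and $U'(s)=iG(s)U(s)$, such that the following hold uniformly in $L$ and $s$.
\begin{enumerate}
\item[(a)] If $E_{d+1}(s')-E_d(s')\ge\gamma$ for all $s'\in[0,s]$, then $P(s)=U(s)PU(s)^*$.
\item[(b)] $G(s)=\sum_nG_n(s)$, where $G_n(s)$ is quasi-local at $n$ of size one.
\item[(c)] The maps $A\mapsto U(s)^*AU(s)$ and $A\mapsto F_s(A):=\int w(t)\tau_t^s(A)\,dt$ preserve the property of being quasi-local at $n$ of size one.
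\end{enumerate}

Write $H=\sum_nH_n$ with $H_n$ self-adjoint and supported in $B_1(n)$, and set
\[
Z_n:=U(s)^*F_s(H_n+sV_n)U(s)-F_0(H_n).
\]
Since $F_s(H(s))=H(s)$, we have
\begin{equation}\label{eq:conj}
U(s)^*H(s)U(s)=H+\sum_nZ_n .
\end{equation}

We claim that $Z_n$ is quasi-local at $n$ of size $\sqrt s$. The Lieb--Robinson bound gives $\|[V,\tau_t^0(H_n)]\|\le C(1+|t|)^2$. By Duhamel's formula, $\|F_s(H_n)-F_0(H_n)\|\le Cs$. If $A$ is quasi-local of size one, then (b) gives $\|[G(s'),A]\|\le C$, and so $\|U(s)^*AU(s)-A\|\le Cs$. Together, these bounds show that $\|Z_n\|\le Cs$. By (c), the distance from $Z_n$ to the operators supported in $B_r(n)$ is therefore at most $\min\{Cs,C_ar^{-2a}\}\le C_a'\sqrt s\,r^{-a}$. This proves the claim.

Now suppose that the hypothesis of (a) holds on $[0,s]$. The support of the Fourier transform of $w$ ensures that $F_s(A)$ commutes with $P(s)$, and $F_0(A)$ with $P$, for every $A$. Hence each $Z_n$ commutes with $P$, and Proposition~\ref{prop:rel} applies with $\eta=\sqrt s$. Choose $s_0\le1$ so that $C\sqrt{s_0}\le1/4$ in that proposition. For $s\le s_0$, and with $e(s)=E_*+\sum_n\omega(Z_n)$, equation \eqref{eq:conj} gives
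\[
\tfrac34(H-E_*)-\cO(L^{-\infty})\ \le\ U(s)^*H(s)U(s)-e(s)\ \le\ \tfrac54(H-E_*)+\cO(L^{-\infty}).
\]
By the min-max principle and \eqref{eq:spec},
\begin{equation}\label{eq:final}
|E_i(s)-e(s)|=\cO(L^{-\infty})\quad(i\le d),\qquad E_{d+1}(s)-e(s)\ge\tfrac32\gamma-\cO(L^{-\infty}).
\end{equation}

For $L\ge L_1$, with $L_1$ large enough, this implies $E_{d+1}(s)-E_d(s)\ge\frac54\gamma$. The gap is continuous in $s$ and exceeds $\gamma$ at $s=0$. Consequently, there can be no first value $s\in[0,s_0]$ at which it equals $\gamma$. The hypothesis of (a) thus holds on all of $[0,s_0]$, and \eqref{eq:final} proves the spectral assertions.

Finally, if $A$ is supported in a box of radius $R$, then $Z=U(s)^*AU(s)$ is quasi-local of size $\|A\|$ by (c). Conjugating the second bound in \eqref{eq:ltqo} by $U(s)$ gives
\[
\|P(s)AP(s)-\omega(Z)P(s)\|\le\|A\|\,\cO(L^{-\infty}),
\]
which is the last assertion of the theorem.\qed

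\end{document}
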